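\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{knownthm}{Theorem}
\renewcommand{\theknownthm}{\Alph{knownthm}}
\newtheorem{knownlem}[knownthm]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\MM}{\mathcal M}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}
\allowdisplaybreaks

\begin{document}

\title[Rough Operators below $L\log L$]{Weak Type Estimates for Rough Operators in the Plane below $L\log L$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
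We prove that the rough maximal operator $\MM_\Omega$ on $\R^2$, and the rough singular integral $T_\Omega$ with odd kernel, are of weak type $(1,1)$ whenever $\Omega\in L(\log L)^\alpha(\Sp^1)$ for some $\alpha>1/2$. The theorem of Christ and Rubio de Francia requires $\alpha=1$. Our main tool is an endpoint form of the method of rotations: a sum of Hilbert transforms in $M$ arbitrary directions maps $L^1(\ell^1)$ to $L^{1,\infty}$ with norm $O((\log M)^{1/2+\eps})$, and the exponent $1/2$ is optimal. This also determines the logarithmic exponent in the $L^p$ norm, $2<p<\infty$, of the maximal directional Hilbert transform. In the opposite direction, we show that both planar weak type estimates fail for $\alpha=0$, and that the one for $T_\Omega$ fails even for some odd $\Omega\in H^1(\Sp^1)$.
\end{abstract}

\maketitle

\section{Introduction}

A function $\Omega\in L^1(\Sp^{n-1})$, $n\ge2$, gives rise to the maximal operator
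$$\MM_\Omega f(x):=\sup_{r>0}\frac1{r^n}\int_{|y|<r}|\Omega(y/|y|)f(x-y)|\,dy$$
and, if its integral vanishes, to the singular integral
$$T_\Omega f(x):=\mathrm{p.v.}\int_{\R^n}\frac{\Omega(y/|y|)}{|y|^n}f(x-y)\,dy .$$
By the method of rotations of Calder\'on and Zygmund \cite{CZ}, $\MM_\Omega$ is bounded on $L^p$, $1<p<\infty$, for every integrable $\Omega$, and so is $T_\Omega$ if $\Omega$ is odd. Without oddness, $T_\Omega$ is bounded when $\Omega\in L\log L$ \cite{CZ}, and more generally when $\Omega$ lies in the Hardy space $H^1(\Sp^{n-1})$ \cite{CW,Con}. For weighted and multilinear versions of the $L^p$ theory, see \cite{Duo,Wa} and the recent paper of Park \cite{Park}.

The method of rotations breaks down at $p=1$, because $L^{1,\infty}$ is not normable. The endpoint theory has instead been built on $L^2$ arguments, beginning with Christ \cite{Ch} and Hofmann \cite{Ho}. Its central result is due to Christ and Rubio de Francia, and to Seeger for $T_\Omega$ in higher dimensions.

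\begin{knownthm}\cite{CR,Se}\label{known}
If $\Omega\in L\log L(\Sp^{n-1})$, then $\MM_\Omega$ is of weak type $(1,1)$. If moreover $\Omega$ has integral zero, then so is $T_\Omega$.
\end{knownthm}

Lai \cite{Lai} has extended this to the maximal truncations of $T_\Omega$. For $T_\Omega$ with a general kernel, the class $L\log L$ cannot be enlarged, even if $L^2$ boundedness is assumed \cite{Bh}. For $\MM_\Omega$ and for odd kernels, however, the $L^p$ theory needs no logarithm at all. Stein asked whether $\MM_\Omega$ is of weak type $(1,1)$ for every $\Omega\in L^1$, and the same has been asked of $T_\Omega$ for odd $\Omega\in L^1$ and for $\Omega\in H^1$; see \cite{CJ,GS}. There are positive results under an entropy condition \cite{RF}, under monotonicity conditions \cite{Hu}, and for a subclass of $H^1(\Sp^1)$ \cite{Stef}. Recently Chen and Ji \cite{CJ} enlarged the class of admissible kernels for $\MM_\Omega$ by means of Hausdorff--Choquet spaces. As far as we know, no Orlicz class larger than $L\log L$ has been shown to suffice in any dimension.

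Our first theorem provides such a class in the plane.

\begin{theorem}\label{main}
Let $\alpha>1/2$ and $\Omega\in L(\log L)^\alpha(\Sp^1)$. Then
$$\|\MM_\Omega f\|_{L^{1,\infty}(\R^2)}\lesssim_\alpha\|\Omega\|_{L(\log L)^\alpha}\|f\|_{L^1(\R^2)}$$
for all $f\in L^1(\R^2)$. If $\Omega$ is odd, then also
$$\|T_\Omega f\|_{L^{1,\infty}(\R^2)}\lesssim_\alpha\|\Omega\|_{L(\log L)^\alpha}\|f\|_{L^1(\R^2)}$$
for all $f\in C_c^\infty(\R^2)$.
\end{theorem}

Theorem \ref{main} rests on a substitute for the method of rotations at $p=1$. We call a function $m$ on $\R$ a \emph{Mikhlin symbol} if $|m^{(i)}(\tau)|\le C|\tau|^{-i}$ for $0\le i\le10$. For $v\in\R^2\setminus\{0\}$, let $m(D_v)$ be the Fourier multiplier operator on $\R^2$ with symbol $m(v\cdot\zeta)$. When $m=-i\sgn$, this is the directional Hilbert transform $H_v$. We write $e_s:=(1,s)$.

\begin{theorem}\label{rot}
Let $\alpha>1/2$ and $M\ge2$. Suppose that the operators $T_0,\dots,T_{M-1}$ are of one of the following forms:
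\begin{enumerate}
\item[(i)] $T_j=H_{v_j}$, with arbitrary nonzero vectors $v_j\in\R^2$;
\item[(ii)] $T_j=m(D_{v_j})$, where $m$ is a Mikhlin symbol, $M$ is a power of $2$, and $v_j=e_{j/M}$.
\end{enumerate}
Then, for all $f_j\in L^1\cap L^2(\R^2)$,
$$\Big\|\sum_jT_jf_j\Big\|_{L^{1,\infty}(\R^2)}\lesssim(\log M)^\alpha\sum_j\|f_j\|_{L^1(\R^2)}.$$
The constant depends only on $\alpha$ and on the Mikhlin constant of $m$.
\end{theorem}

The summation lemma of Stein and Weiss \cite{SW} gives this inequality with $\alpha=1$. Theorem \ref{rot} and its proof have the following consequence.

\begin{corollary}\label{dir}
Let $\alpha>1/2$ and $2<p<\infty$. For any $M\ge2$ nonzero vectors $v_j\in\R^2$,
$$\big\|\max_j|H_{v_j}f|\big\|_{L^p(\R^2)}\lesssim_{\alpha,p}(\log M)^\alpha\|f\|_{L^p(\R^2)}.$$
\end{corollary}

The best earlier bound that we know for arbitrary directions is $\log M$, due to Demeter \cite{De} and to Demeter and Di Plinio \cite{DD}. The latter paper also obtains bounds close to $\sqrt{\log M}$ for special sets of directions. By work of Karagulyan \cite{Ka} and of {\L}aba, Marinelli, and Pramanik \cite{LMP}, the norm in Corollary \ref{dir} is at least $c_p\sqrt{\log M}$ for every set of $M$ distinct directions. Thus no exponent below $1/2$ is possible in the corollary, nor, by the interpolation used to prove it, in Theorem \ref{rot}.

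Finally, some condition beyond integrability is needed in Theorem \ref{main}.

\begin{theorem}\label{neg}
There is $\Omega\in L^1(\Sp^1)$ for which $\MM_\Omega$ is not of weak type $(1,1)$. There is an odd $\Omega\in H^1(\Sp^1)$ for which $T_\Omega$ is not of weak type $(1,1)$.
\end{theorem}

We do not decide whether Theorem \ref{main} holds for $0<\alpha\le1/2$, or whether it has an analogue in higher dimensions.

Let us describe the proofs. If $\|\Omega\|_1\le1$ and $\|\Omega\|_\infty\le2^N$, then the argument of \cite{Ch,CR} handles all but $O(N)$ scales above each Calder\'on--Zygmund square. Estimating those scales in $L^1$ produces the logarithm in Theorem \ref{known}. We show that, at a cost of $\log N$, their contribution can be mollified. Here we use an idea of Seeger, Tao, and Wright \cite{STW}: only a few scales separate those absorbed by an exceptional set from those controlled in $L^2$. The mollified sum involves only $2^{O(N)}$ directions, so Theorem \ref{rot} applies to it.

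To prove Theorem \ref{rot}, we decompose each $f_j$ along its own direction in such a way that the \emph{sum} of the good parts is bounded. We do this with the filling scheme of Chacon and Ornstein \cite{CO}. The idea of replacing the Calder\'on--Zygmund decomposition by a balayage of this kind comes from the work of Ouyang, Spector, and Stockdale \cite{OSS} on Riesz transforms. The good parts are estimated in $L^2$ by expanding a square, and the cross terms are controlled by interpolating orthogonality with a $BMO$ bound. Theorem \ref{neg} is obtained from a two-parameter martingale construction.

Section \ref{prelim} collects the auxiliary results. In Section \ref{secmain} we deduce Theorem \ref{main} from Theorem \ref{rot}, which is proved, together with Corollary \ref{dir}, in Section \ref{secrot}. Section \ref{secneg} contains the proof of Theorem \ref{neg}.

\medskip
{\bf Notation}
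We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on fixed exponents and auxiliary functions, and $A\sim B$ if also $B\lesssim A$. For a function $\phi$ on $\R$, we put $\phi_k(t):=2^{-k}\phi(2^{-k}t)$ and $\phi*_vf(z):=\int\phi(t)f(z-tv)\,dt$, and we abbreviate $*_{e_s}$ to $*_s$. The Fourier transform is normalized so that $\phi*_vf=\widehat\phi(D_v)f$. Frequencies are denoted by $\zeta=(\xi,\eta)$, and the side length of a dyadic square $Q$ by $\ell(Q)=2^{k_Q}$.

\section{Preliminaries}\label{prelim}

\subsection{Sums in weak $L^1$ and random signs}
Since $\sum_{i\ge1}(2i^2)^{-1}<1$, we have
\begin{equation}\label{quasi}
\Big\|\sum_{i\ge1}F_i\Big\|_{1,\infty}\le2\sum_{i\ge1}i^2\|F_i\|_{1,\infty}.
\end{equation}
We also recall the Paley--Zygmund inequality: for independent random signs and an absolute constant $c>0$,
\begin{equation}\label{PZ}
\mathbb P\Big(\Big|\sum_i\pm a_i\Big|\ge\frac12\Big(\sum_i|a_i|^2\Big)^{1/2}\Big)\ge c.
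\end{equation}

\subsection{Interpolation inequalities}
The sharp maximal function inequality of Fefferman and Stein \cite{FS} implies that, for $2<q<\infty$ and $u\in L^2(\R^2)$,
\begin{equation}\label{bmo}
\|u\|_q^q\lesssim_q\|u\|_2^2\,\|u\|_{BMO}^{q-2}.
\end{equation}
We need a two-parameter analogue. Let $H^1_{\rm prod}$ be the product Hardy space on $\R\times\R$. The identity and the double Hilbert transform both map it boundedly into $L^1$.

\begin{knownlem}\cite{CF}\label{CFlem}
Let $1<p<2$, $\phi\in L^p(\R^2)$, and $a>0$. Then $\phi=\phi'+\phi''$, where $\|\phi'\|_2^2\lesssim_p a^{2-p}\|\phi\|_p^p$ and $\|\phi''\|_{H^1_{\rm prod}}\lesssim_p a^{1-p}\|\phi\|_p^p$.
\end{knownlem}

\begin{lemma}\label{sector}
Let $2<q<\infty$, and let $\Pi$ be the Fourier projection onto a double sector $\{s<-\xi/\eta<s'\}$. If $h\in L^2(\R^2)$ and $|h|\le1$, then $\|\Pi h\|_q^q\lesssim_q\|\Pi h\|_2^2$, uniformly in $s$ and $s'$.
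\end{lemma}

\begin{proof}
The claim is invariant under linear changes of variables, so we may assume that the symbol of $\Pi$ is $\frac12(1+\sgn\xi\sgn\eta)$. Then $\Pi$ maps $H^1_{\rm prod}$ to $L^1$. Let $p=q'$ and $\phi\in L^p\cap L^2$ with $\|\phi\|_p=1$. By Lemma \ref{CFlem},
$$|\langle\Pi h,\phi\rangle|\le\|\Pi h\|_2\|\phi'\|_2+\|\Pi\phi''\|_1\lesssim a^{1-p/2}\|\Pi h\|_2+a^{1-p}.$$
Taking $a=\|\Pi h\|_2^{-2/p}$ gives the bound $\|\Pi h\|_2^{2/q}$.
\end{proof}

\subsection{Kernel estimates}
Fix a real function $\psi\in C_c^\infty(\R)$ supported in $\{1/4\le|t|\le4\}$. No cancellation of $\psi$ is assumed in this section. For a bounded function $\omega$ vanishing outside $[0,1)$, let
$$K_k^\omega(x,y):=\frac{\psi_k(x)}{|x|}\,\omega(y/x),\qquad\text{so that}\qquad K_k^\omega*f=\int\omega(s)\,\psi_k*_sf\,ds.$$
Let $z=(z_1,z_2)$ and $s$ satisfy $z_2\ne sz_1$. If $te_s-z=t'e_{s'}$, then
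$$t=\frac{z_2-s'z_1}{s-s'},\qquad t'=\frac{z_2-sz_1}{s-s'},\qquad\frac{ds'}{dt}=\frac{s-s'}{t'}.$$
Changing variables from $t$ to $s'$, we obtain
\begin{equation}\label{cross}
\int\psi_k(t)K_{k'}^{\omega'}(te_s-z)\,dt=\int\omega'(s')J_z(s,s')\,ds',\qquad J_z(s,s'):=\frac{\psi_k(t)\psi_{k'}(t')}{|s-s'|}.
\end{equation}
The same identity holds with $|\psi|$ in place of $\psi$. The next lemma is a version of the smoothing estimates in \cite{Ch,CR,Ho}.

\begin{lemma}\label{holder}
Let $|\omega|,|\omega'|\le1$, $k'\le k$, and $\Phi(z):=\int K_k^\omega(w)K_{k'}^{\omega'}(w-z)\,dw$. Then, for $z,\tilde z\ne0$,
$$|\Phi(z)-\Phi(\tilde z)|\lesssim\frac{(2^{-k'}|z-\tilde z|)^{1/2}}{2^k\min(|z|,|\tilde z|)}.$$
\end{lemma}

\begin{proof}
By \eqref{cross}, it suffices to estimate the integral of $|J_z-J_{\tilde z}|$ over $[0,1]^2$. Consider the region $|s-s'|\sim a$, where $a\le1$ is dyadic. There $|J_z|\lesssim2^{-k-k'}a^{-1}$, and a derivative in $z$ costs a factor $(2^{k'}a)^{-1}$. Hence
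$$|J_z-J_{\tilde z}|\lesssim2^{-k-k'}a^{-3/2}(2^{-k'}|z-\tilde z|)^{1/2}.$$
Moreover, $J_z\ne0$ forces $|z_2-sz_1|\lesssim2^{k'}a$, which confines $s\in[0,1]$ to a set of measure $\lesssim2^{k'}a/|z|$. (If $|z_2|>2|z_1|$, this set is empty unless $|z|\lesssim2^{k'}a$.) So the support of $J_z-J_{\tilde z}$ in this region has measure $\lesssim2^{k'}a^2/\min(|z|,|\tilde z|)$. Multiplying the two bounds and summing over $a$ proves the lemma.
\end{proof}

\subsection{Calder\'on--Zygmund decomposition}\label{czsec}
Given $f\in L^1(\R^2)$, let $\QQ$ be the family of Whitney squares of the set where the Hardy--Littlewood maximal function of $f$ exceeds $1$; see \cite[Chapters I and VI]{St}. Then $f=g+\sum_{Q\in\QQ}b_Q$, where $b_Q$ is supported in $Q$ and
$$\|g\|_\infty\lesssim1,\quad\|g\|_1\le\|f\|_1,\quad\int b_Q=0,\quad\|b_Q\|_1\lesssim|Q|,\quad\sum_{Q\in\QQ}|Q|\lesssim\|f\|_1.$$
Each square touches $O(1)$ others, and squares $Q,Q'$ that do not touch satisfy $\dist(Q,Q')\ge\frac14\max(\ell(Q),\ell(Q'))$.

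\begin{lemma}\label{orth}
Let $l\ge0$ be an integer and let $\rho,N>0$. For $p\in Q\in\QQ$, let $\omega_p$ be a function on $[0,1)$ with $|\omega_p|\le2^N$. Let $\kappa_p$ be a probability measure on the set of $\tilde p$ with $|\tilde p-p|\le\rho\,\ell(Q)$ and $\dist(\tilde p,Q)\le\ell(Q)/100$. Assume that both depend measurably on $p$, and set
$$W_Q(z):=\iint b_Q(p)\big[K_{k_Q+l}^{\omega_p}(z-p)-K_{k_Q+l}^{\omega_p}(z-\tilde p)\big]\,d\kappa_p(\tilde p)\,dp.$$
Then, for every $\QQ'\subset\QQ$,
$$\Big\|\sum_{Q\in\QQ'}W_Q\Big\|_2^2\lesssim\sum_{Q\in\QQ'}\Big(\|W_Q\|_2^2+2^{2N}(2^{-l}\rho)^{1/2}|Q|\Big).$$
\end{lemma}

\begin{proof}
We may assume that $\QQ'$ is finite, and expand the square. Pairs of touching squares contribute $O(\sum\|W_Q\|_2^2)$. Suppose that $Q,Q'$ do not touch and $\ell(Q')\le\ell(Q)$. Applying Lemma \ref{holder} to the difference in $W_{Q'}$ gives
$$|\langle W_Q,W_{Q'}\rangle|\lesssim2^{2N}(2^{-l}\rho)^{1/2}\frac{|Q||Q'|}{2^l\ell(Q)\dist(Q,Q')}.$$
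The inner product vanishes unless $\dist(Q,Q')\lesssim2^l\ell(Q)$. For fixed $Q$, the sum of $|Q'|/\dist(Q,Q')$ over these squares $Q'$ is $\lesssim\int_{|z|\lesssim2^l\ell(Q)}|z|^{-1}dz\lesssim2^l\ell(Q)$.
\end{proof}

In particular, take $\omega_p=\omega$ with $|\omega|\le2^N$, and let $\kappa_p$ be the unit mass at the center of $Q$. Then $W_Q=K^\omega_{k_Q+l}*b_Q$ and $\|W_Q\|_2^2\lesssim2^{2N-2l}|Q|$, so
\begin{equation}\label{large}
\Big\|\sum_{Q\in\QQ'}K^\omega_{k_Q+l}*b_Q\Big\|_2^2\lesssim2^{2N-l/2}\sum_{Q\in\QQ'}|Q|.
\end{equation}

\section{Proof of Theorem \ref{main}}\label{secmain}

Until Section \ref{finish}, $N\ge2$ is an integer, $L:=10N$, and $\omega$ is a function on $[0,1)$ with
\begin{equation}\label{norm}
\|\omega\|_1\le1,\qquad\|\omega\|_\infty\le2^N.
\end{equation}
Both parts of the theorem will follow from the next estimate.

\begin{proposition}\label{signs}
Let $\alpha>1/2$ and $\int\psi=0$. Let $(\eps_k)$ be a finitely supported sequence with $|\eps_k|\le1$, and let $Tf:=\sum_k\eps_kK_k^\omega*f$. Then $\|Tf\|_{1,\infty}\lesssim N^\alpha\|f\|_1$.
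\end{proposition}

The function $m(\tau):=\sum_k\eps_k\widehat\psi(2^k\tau)$ is a Mikhlin symbol, uniformly in $(\eps_k)$. Decompose $f$ as in Section \ref{czsec}. We call a function \emph{negligible} if, outside a set of measure $\lesssim\|f\|_1$, it equals $F'+F''$ with
$$\|F'\|_1\lesssim\|f\|_1\log N,\qquad\|F''\|_2^2\lesssim\|f\|_1.$$
With $M:=2^{2L}$, we will show that
\begin{equation}\label{goal}
Tf=\sum_{j=0}^{M-1}m(D_{e_{j/M}})f_j+(\text{negligible}),\qquad\text{where }\ \sum_j\|f_j\|_1\lesssim\|f\|_1.
\end{equation}
Since $m$ has an integrable kernel, Theorem \ref{rot}(ii) extends to all $f_j\in L^1$. Together with Chebyshev's inequality it gives $|\{|Tf|>1\}|\lesssim N^\alpha\|f\|_1$, and the proposition follows by homogeneity.

As $T=\int\omega(s)m(D_{e_s})\,ds$ is bounded on $L^2$, the function $Tg$ is negligible. It remains to consider the terms $\eps_kK_k^\omega*b_Q$.

\subsection{The case when $k<k_Q$ or $k>k_Q+L$}
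The terms with $k<k_Q$ are supported in a fixed dilate of $Q$. By \eqref{large}, the sum of the terms with $k>k_Q+L$ has $L^2$ norm $\lesssim\sum_{l>L}2^{N-l/4}\|f\|_1^{1/2}\lesssim\|f\|_1^{1/2}$. Here and below, for fixed $l$ the factor $\eps_{k_Q+l}$ is absorbed into $b_Q$. Both sums are therefore negligible.

\subsection{The case when $k_Q\le k\le k_Q+L$}
We first treat a single square. The $L^2$ computation below is of the kind introduced by C\'ordoba \cite{Cor}.

\begin{lemma}\label{local}
Let $Q\in\QQ$. There exist a set $E_Q$ with $|E_Q|\lesssim|Q|$ and, depending measurably on $(p,s)\in Q\times[0,1)$, a possibly empty interval of integers $\Lambda(p,s)\subset[k_Q,k_Q+L]$, with the following properties. If
$$\omega_{p,k}(s):=\omega(s)\one_{\Lambda(p,s)}(k),\qquad F_{Q,k}(z):=\int b_Q(p)K_k^{\omega_{p,k}}(z-p)\,dp,$$
then
\begin{align}
\sum_{k=k_Q}^{k_Q+L}\|K_k^\omega*b_Q-F_{Q,k}\|_{L^1(\R^2\setminus E_Q)}&\lesssim|Q|\log N,\label{loc1}\\
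\|F_{Q,k}\|_2^2&\lesssim N^{-2}|Q|.\label{loc2}
\end{align}
\end{lemma}

\begin{proof}
By translation and dilation, we may assume that $Q=[0,1]^2$. Let $d\mu:=|b_Q|\,dp$ and $d\nu:=|\omega|\,ds$. Let $a(p,s):=p_2-sp_1$ be the intercept of the line through $p$ with slope $s$. For fixed $(p,s)$, set
$$d(p'):=|a(p',s)-a(p,s)|,\qquad U(r):=\mu\{d\le r\},\qquad V(r):=\nu([s-r,s+r]),$$
and
$$D_k(p,s):=\sup_{r>0}\frac{U(r)V(2^{-k}r)}{2^kr}.$$
Clearly $D_{k+1}\le D_k/2$. Hence $\Lambda(p,s):=\{0\le k\le L:D_k(p,s)\le N^{-3}\}$ is an interval.

We claim that, for each $0\le k\le L$, the segments $\{p+te_s:|t|\le2^{k+2}\}$ with $D_k(p,s)>N$ lie in a set $E_k$ of measure $\lesssim1/N$. Let $\pi$ be the image of $\mu\times\nu$ under the map $(p,s)\mapsto(a(p,s),2^ks)$; its total mass is $O(1)$. If $d(p')\le r$ and $|s'-s|\le2^{-k}r$, then $|a(p',s')-a(p,s)|\le2r$. So if $D_k(p,s)>N$, the image of $(p,s)$ is the center of a disc of some radius $3r$ whose $\pi$-measure exceeds $N2^kr$. By Vitali's lemma, these images are covered by discs of radii $15r_i$ with $\sum_i2^kr_i\lesssim1/N$. The segments belonging to the $i$-th disc lie in a parallelogram of area $\lesssim2^kr_i$. This proves the claim.

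Let $E_Q:=\bigcup_{k=0}^LE_k$, so that $|E_Q|\lesssim1$. Outside $E_Q$, only the pairs $(p,s)$ with $N^{-3}<D_k(p,s)\le N$ contribute to $K_k^\omega*b_Q-F_{Q,k}$. Each pair satisfies this condition for $O(\log N)$ values of $k$, and \eqref{loc1} follows.

Next, since $|F_{Q,k}|\le|K_k^\omega|*\mu$,
$$\|F_{Q,k}\|_2^2\le\iint_{D_k\le N^{-3}}\Big(\int|\psi_k(t)|\,(|K_k^\omega|*\mu)(p+te_s)\,dt\Big)d\mu(p)\,d\nu(s).$$
We apply \eqref{cross} with $k'=k$ and $z=p'-p$. On the support of $J_z$ we have $2^{-k-2}d(p')\le|s-s'|\le2^{2-k}d(p')$. The inner integral is therefore at most a constant times
$$\int\frac{V(2^{2-k}d(p'))}{2^kd(p')}\,d\mu(p')\lesssim\int\min\Big(\frac{N^{-3}}{U(d(p'))},\,2^N\Big)d\mu(p'),$$
where we used $D_k\le N^{-3}$ and $\|\omega\|_\infty\le2^N$. As $U$ is the continuous distribution function of $d$, the last integral equals
$$\int_0^{\mu(Q)}\min(N^{-3}/u,\,2^N)\,du\lesssim N^{-2}.$$
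This proves \eqref{loc2}.
\end{proof}

By \eqref{loc1}, we may replace $K_k^\omega*b_Q$ by $F_{Q,k}$ with a negligible error. Let $\varphi_Q\ge0$ be a smooth function of integral one, supported in $\{|z|\le2^{-L}\ell(Q)\}$, with $\|\nabla\varphi_Q\|_1\lesssim2^L/\ell(Q)$. Lemma \ref{orth} with $\rho=2^{-L}$ and \eqref{loc2} give
$$\sum_{l=0}^L\Big\|\sum_Q\eps_{k_Q+l}\big(F_{Q,k_Q+l}-F_{Q,k_Q+l}*\varphi_Q\big)\Big\|_2\lesssim L\big(N^{-1}+2^{N-L/4}\big)\|f\|_1^{1/2}\lesssim\|f\|_1^{1/2}.$$
Up to a negligible function, $Tf$ thus equals
\begin{equation}\label{smooth}
\sum_Q\sum_k\eps_kF_{Q,k}*\varphi_Q=\sum_Q\iint b_Q(p)\,\omega(s)\,(\Psi_{p,s}*_s\varphi_Q)(\cdot-p)\,ds\,dp,
\end{equation}
where $\Psi_{p,s}:=\sum_{k\in\Lambda(p,s)}\eps_k\psi_k$.

We make two changes in \eqref{smooth}. First, with $\bar s:=\lfloor Ms\rfloor/M$,
$$\|\Psi_{p,s}*_s\varphi_Q-\Psi_{p,s}*_{\bar s}\varphi_Q\|_1\lesssim\sum_{k\le k_Q+L}2^kM^{-1}\|\nabla\varphi_Q\|_1\lesssim1.$$
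Second, fix $\theta\in C_c^\infty(\R)$ with integral one. Then $\|\psi_k*\theta_i\|_1\lesssim2^{k-i}$ for $k<i$, and $\|\psi_k*\theta_i-\psi_k\|_1\lesssim2^{i-k}$ for $k\ge i$. Writing $\Lambda(p,s)=[i_1,i_2)$ and $\Theta_{p,s}:=\theta_{i_1}-\theta_{i_2}$, we deduce that
$$\|\Psi_{p,s}-m(D)\Theta_{p,s}\|_{L^1(\R)}\lesssim1,\qquad\|\Theta_{p,s}\|_{L^1(\R)}\lesssim1.$$
Consequently \eqref{smooth} differs by $O(\|f\|_1)$ in $L^1$ from $\sum_jm(D_{e_{j/M}})f_j$, where
$$f_j:=\sum_Q\iint_{\bar s=j/M}b_Q(p)\,\omega(s)\,(\Theta_{p,s}*_{\bar s}\varphi_Q)(\cdot-p)\,ds\,dp.$$
Since $\sum_j\|f_j\|_1\lesssim\|f\|_1$, this proves \eqref{goal} and Proposition \ref{signs}.

\subsection{The maximal operator}
Let $\phi\ge0$ be smooth, even, and supported in $\{1/2\le|t|\le2\}$, with $\sum_k\phi(2^{-k}t)=1$ for $t\ne0$. Set $A_kf:=\int\omega(s)\,\phi_k*_sf\,ds$. We claim that, for every $\alpha>1/2$,
\begin{equation}\label{max}
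\big\|\sup_k|A_kf|\big\|_{1,\infty}\lesssim N^\alpha\|f\|_1.
\end{equation}
Choose an integer $r$ with $L<2^r\le2L$. The binary expansion of $k$ gives
$$\sup_k|A_kf|\le\sup_i|A_{i2^r}f|+\sum_{a=0}^{r-1}\Big(\sum_i|A_{i2^a}f-A_{(i+1)2^a}f|^2\Big)^{1/2}.$$
Every finite sum $\sum_i\pm(A_{i2^a}-A_{(i+1)2^a})$ is covered by Proposition \ref{signs}, with $\psi=\phi-\phi_1$. By \eqref{PZ} and Fubini's theorem, each of the $r$ square functions has weak $L^1$ norm $\lesssim N^\alpha\|f\|_1$. Adding them by \eqref{quasi} costs a power of $\log N$, which is harmless because $\alpha>1/2$ is arbitrary.

For the first term, decompose $f$ as before. We have $\sup_k|A_kg|\lesssim1$, and $A_kb_Q$ is supported in a fixed dilate of $Q$ when $k<k_Q$. The interval $[k_Q,k_Q+L]$ contains at most one multiple of $2^r$, so the corresponding terms have total $L^1$ norm $\lesssim\|f\|_1$. Finally, \eqref{large} with $\psi=\phi$ yields
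$$\sum_{l>L}\Big(\sum_k\Big\|\sum_{Q:\,k_Q=k-l}A_kb_Q\Big\|_2^2\Big)^{1/2}\lesssim\|f\|_1^{1/2}.$$
Hence $\|\sup_i|A_{i2^r}f|\|_{1,\infty}\lesssim\|f\|_1$, and \eqref{max} follows.

\subsection{Completion of the proof}\label{finish}
By homogeneity, assume that $\int|\Omega|\log^\alpha(e+|\Omega|)\le1$. Splitting the plane into four double sectors and rotating, we may also assume that $\Omega$ vanishes outside $\{0\le y/x<1\}$.

For the maximal operator, put $\omega(s):=\sum_\pm|\Omega(\pm e_s/|e_s|)|$. Then $\MM_\Omega f\lesssim\sup_kA_k|f|$. For odd $\Omega$, put instead $\omega(s):=\Omega(e_s/|e_s|)/(1+s^2)$ and $\psi(t):=\phi(t)/t$. Then $T_\Omega f=\sum_kK_k^\omega*f$ pointwise for $f\in C_c^\infty$.

In either case, let $\omega^1$ be the part of $\omega$ where $|\omega|\le4$, and for $i\ge2$ let $\omega^i$ be the part where $2^{2^{i-1}}<|\omega|\le2^{2^i}$. With $c_i:=\|\omega^i\|_1+2^{-2^i}$, the function $\omega^i/c_i$ satisfies \eqref{norm} for $N=2^{i+1}$. Fix $1/2<\beta<\alpha$. By \eqref{max}, or by Proposition \ref{signs} and Fatou's lemma, the operator associated with $\omega^i$ has weak type $(1,1)$ norm $\lesssim2^{i\beta}c_i$. Since
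$$\sum_ii^22^{i\beta}c_i\lesssim1+\int|\omega|\log^\alpha(e+|\omega|)\lesssim1,$$
Theorem \ref{main} follows from \eqref{quasi}.\qed

\section{Proof of Theorem \ref{rot}}\label{secrot}

\subsection{The $L^2$ estimate}
In case (ii), the following estimate is close to the dual of a weak $L^2$ bound obtained in \cite{DD} by time-frequency analysis. We prove both cases directly.

\begin{proposition}\label{L2}
Under the hypotheses of Theorem \ref{rot}, suppose that $G:=\sum_j|g_j|$ is integrable and $G\le1$. Then
$$\Big\|\sum_jT_jg_j\Big\|_2^2\lesssim(\log M)^{2\alpha}\|G\|_1.$$
\end{proposition}

\begin{proof}
Fix $2<q<\infty$ with $1+3/q\le2\alpha$, and write $\sigma:=-\xi/\eta$.

\emph{Case} (i). We merge parallel vectors, add vectors with $g_j=0$, and rotate. We may thus assume that $M=2^N$ and $v_j=e_{s_j}$, where $s_0<\dots<s_{M-1}$. The symbol of $T_j$ is then
$$-i\sgn(\eta)\big(\sgn(s_0-\sigma)+2\cdot\one_{(s_0,s_j)}(\sigma)\big).$$
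For integers $a\le b$, let $\Pi_{[a,b)}$ be the Fourier projection onto $\{s_a<\sigma<s_b\}$. It suffices to estimate $S:=\sum_j\Pi_{[0,j)}g_j$.

For $1\le n\le N$, let $\mathcal D_n$ be the family of dyadic intervals $I\subset[0,M)$ of length $2^{N-n}$ that are left halves of their parents. Let $I^+$ denote the corresponding right half, and put $F_I:=\sum_{j\in I^+}g_j$. The interval $[0,j)$ is the disjoint union of those $I$ with $j\in I^+$, so
$$S=\sum_{n=1}^NS_n,\qquad S_n:=\sum_{I\in\mathcal D_n}\Pi_IF_I.$$
By orthogonality, $\|S_n\|_2^2\le\|G\|_1$. For $I\in\mathcal D_n$, let
$$U_I:=\Pi_I(S_1+\dots+S_{n-1})=\Pi_I\Big(\sum_{I'\supsetneq I}F_{I'}\Big),$$
where $I'$ runs over left halves. The intervals $(I')^+$ are pairwise disjoint, so the last sum is bounded by $1$. Lemma \ref{sector} and orthogonality give
$$\sum_{I\in\mathcal D_n}\|U_I\|_q^q\lesssim\sum_{I\in\mathcal D_n}\|U_I\|_2^2\le N^2\|G\|_1.$$
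Also $\sum_{I\in\mathcal D_n}\|F_I\|_{q'}^{q'}\le\|G\|_1$. By H\"older's inequality,
$$|\langle S_n,S_1+\dots+S_{n-1}\rangle|\le\sum_{I\in\mathcal D_n}|\langle F_I,U_I\rangle|\lesssim N^{2/q}\|G\|_1.$$
Summing over $n$, we obtain $\|S\|_2^2\lesssim N^{1+2/q}\|G\|_1$.

\emph{Case} (ii). Let $M=2^N$ and $s_j=j/M$. Now $I$ denotes a dyadic subinterval of $[0,1)$ of length $2^{-n}$, $0\le n\le N$, with left endpoint $s_I$ and parent $\hat I$. Put $G_I:=\sum_{s_j\in I}|g_j|$. Fix a smooth function $\chi$ supported in $[-5,5]$ and equal to $1$ on $[-4,4]$, and set
$$\chi_I(\zeta):=\chi\Big(\frac{\sigma-s_I}{|I|}\Big),\qquad\tilde\chi_I(\zeta):=\chi\Big(\frac{\sigma-s_I}{3|I|}\Big),\qquad\beta_I:=\chi_{\hat I}-\chi_I,$$
with the convention $\chi_{\hat I}=1$ when $n=0$. For $n\ge1$, the function $\beta_I$ is supported where $4|I|\le|\sigma-s_I|\le11|I|$, and $\tilde\chi_I\beta_I=\beta_I$. Let
$$S_I:=\sum_{s_j\in I}\beta_I(D)T_jg_j,\qquad S_n:=\sum_{|I|=2^{-n}}S_I.$$
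By telescoping,
$$\sum_jT_jg_j=\sum_{n=0}^NS_n+\sum_j\chi_{[s_j,s_j+1/M)}(D)T_jg_j.$$
The terms of the last sum have boundedly overlapping Fourier supports, so its squared $L^2$ norm is $\lesssim\|G\|_1$.

Call a symbol $a$ \emph{$I$-regular} if, as a function of $\zeta_I:=(\xi+s_I\eta,|I|\eta)$, it satisfies $|\partial^\gamma a|\lesssim|\zeta_I|^{-|\gamma|}$ for $|\gamma|\le5$. Such symbols are $L^p$ multipliers for $1<p<\infty$, uniformly in $I$. For $s\in I$ we have $|\xi+s\eta|\sim|\zeta_I|$ on the support of $\beta_I$. Hence $a_s:=\beta_I\,m(\xi+s\eta)$ and $|I|\partial_sa_s$ are $I$-regular. From the identity
$$S_I=a_{s_I}(D)\sum_{s_j\in I}g_j+\int_I(\partial_sa_s)(D)\Big(\sum_{s_j\in I,\ s_j>s}g_j\Big)ds$$
we obtain, for arbitrary functions $g_j\in L^p$,
\begin{equation}\label{SI}
\|S_I\|_p\lesssim_p\|G_I\|_p,\qquad1<p<\infty.
\end{equation}
In particular $\|S_n\|_2^2\lesssim\|G\|_1$, by the bounded overlap of the supports of the $\beta_I$.

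For $|I|=2^{-n}$ with $n\ge6$, let $U_I:=\tilde\chi_I(D)(S_1+\dots+S_{n-5})$. A term $S_{I'}$ contributes to $U_I$ only if $3|I'|\le|s_I-s_{I'}|\le12|I'|$. There are $O(N)$ such intervals $I'$, and they have bounded overlap. Thus \eqref{SI} and H\"older's inequality give, again for arbitrary $g_j$,
\begin{equation}\label{UI}
\|U_I\|_{q'}\lesssim\sum_{I'}\|G_{I'}\|_{q'}\lesssim N^{1/q}\|G\|_{q'}.
\end{equation}
For these $I'$, the linear map $\zeta_I\mapsto\zeta_{I'}$ has norm $\lesssim|I'|/|I|$, while $|\zeta_{I'}|\gtrsim|\zeta_I||I'|/|I|$ on the support of $\tilde\chi_I$. By the chain rule, the product of $\tilde\chi_I$ with an $I'$-regular symbol is $I$-regular. Hence $U_I=\sum_ja_j(D)g_j$ with $I$-regular symbols $a_j$.

Pass to the coordinates dual to $\zeta_I$. In them, the kernel of each $a_j(D)$ has gradient $O(|z|^{-3})$. Given a square $R$, split each $g_j$ into its parts inside and outside $3R$. By \eqref{UI}, the first parts contribute a function whose absolute value has average $\lesssim N^{1/q}$ on $R$. Since $G\le1$, the second parts contribute a function of oscillation $O(1)$ on $R$. So $\|U_I\|_{BMO}\lesssim N^{1/q}$ in these coordinates, and \eqref{bmo} gives $\|U_I\|_q^q\lesssim N\|U_I\|_2^2$. This last inequality does not depend on the coordinates. Therefore
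$$\sum_{|I|=2^{-n}}\|U_I\|_q^q\lesssim N\|S_1+\dots+S_{n-5}\|_2^2\lesssim N^3\|G\|_1.$$
Combining this with \eqref{SI} for $p=q'$, we find
$$|\langle S_n,S_1+\dots+S_{n-5}\rangle|\le\sum_{|I|=2^{-n}}|\langle S_I,U_I\rangle|\lesssim N^{3/q}\|G\|_1.$$
The remaining $O(N)$ inner products $\langle S_n,S_{n'}\rangle$ are each $O(\|G\|_1)$. Hence $\|\sum_nS_n\|_2^2\lesssim N^{1+3/q}\|G\|_1$.
\end{proof}

\subsection{A decomposition at variable height}
Let $m$ be a Mikhlin symbol, $v\ne0$, and $\delta>0$. Let $P:=e^{-\delta|D_v|}$, which is convolution along $v$ with the Poisson kernel $\delta/(\pi(\delta^2+t^2))$. Write $m=m_0+m_1$, where $m_0(\tau):=m(\tau)\chi(\delta\tau)$, and set
$$T:=m(D_v),\qquad T^\delta:=m_0(D_v)P.$$
For $f\in L^2$ we have $T^\delta f\to Tf$ in $L^2$ as $\delta\to0$.

\begin{lemma}\label{fill}
Let $f\in L^1\cap L^2(\R^2)$ and $c\in L^\infty(\R^2)$ be nonnegative. There is a function $g$ such that $0\le g\le c$, $\|g\|_1\le\|f\|_1$, and
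$$\int_{\{g<c\}}|T^\delta f-Tg|\lesssim\|f\|_1,$$
with a constant independent of $c$, $v$, and $\delta$.
\end{lemma}

\begin{proof}
Starting from $h^0:=Pf$ and $c^0:=c$, define
$$g^i:=\min(h^i,c^i),\qquad c^{i+1}:=c^i-g^i,\qquad h^{i+1}:=P(h^i-g^i).$$
Let $g:=\sum_ig^i$ and $h:=\sum_ih^i\in[0,\infty]$. Then $g\le\min(c,h)$. Since $\int g^i=\int h^i-\int h^{i+1}$, we have $\|g\|_1\le\|f\|_1$. At a point where $g<c$, all $c^i$ are positive, so $g^i=h^i$ for all $i$. Thus
\begin{equation}\label{gh}
h=g\quad\text{on }\{g<c\}.
\end{equation}

The function $u^n:=\sum_{i<n}(h^i-g^i)\ge0$ satisfies
$$u^n-Pu^n=Pf-\sum_{i<n}g^i-h^n,\qquad Pu^n\le h.$$
Since $0\le h^n\le P^{n+1}f\to0$ in $L^2$ and $g\in L^1\cap L^\infty$, we see that $u^n-Pu^n\to Pf-g$ in $L^2$. The symbol $m_0(\tau)(1-e^{-\delta|\tau|})$ is supported in $|\tau|\le5/\delta$, and its derivative of order $i\le3$ is $O(\delta|\tau|^{1-i})$. By a dyadic decomposition, its kernel is at most a constant times
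$$\sum_{2^l\lesssim1/\delta}\delta\,4^l(1+2^l|t|)^{-3}\lesssim\frac{\delta}{\delta^2+t^2}.$$
Hence $|m_0(D_v)(u^n-Pu^n)|\lesssim Pu^n\le h$. Letting $n\to\infty$ and using \eqref{gh}, we obtain
$$\int_{\{g<c\}}|T^\delta f-m_0(D_v)g|\lesssim\|g\|_1.$$

It remains to prove the same bound for $m_1(D_v)g$. We work on a fixed line $z_0+\R v$, identified with $\R$ and divided into intervals $J$ of length $\delta$. The kernel of $m_1$ is $O(\delta/t^2)$ for $|t|\ge\delta$, so
$$\sum_J\int_J|m_1(D)(g\one_{\R\setminus3J})|\lesssim\int g.$$
Each $h^i$ is the Poisson integral of a nonnegative function, and therefore $\sup_{3J}h\lesssim\inf_{3J}h$. Let $J':=J\cap\{g<c\}$, and suppose that $|J'|>0$. By \eqref{gh}, $|J'|\inf_{3J}h\le\int_Jg$. The Cauchy--Schwarz inequality and the bound $g\le h$ now give
$$\int_{J'}|m_1(D)(g\one_{3J})|\lesssim\Big(|J'|\,\sup_{3J}h\int_{3J}g\Big)^{1/2}\lesssim\int_{3J}g.$$
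Summing over $J$ and integrating over the lines finishes the proof.
\end{proof}

\subsection{Completion of the proof}
We may assume that $f_j\ge0$. Let $A:=(\log M)^\alpha$ and $B:=\sum_j\|f_j\|_1$. Fix $\delta>0$. For $j=0,1,\dots,M-1$ in turn, apply Lemma \ref{fill} to $T_j$ and $f_j$ with the height
$$c_j:=A^{-1}-\sum_{i<j}g_i,$$
and call the resulting function $g_j$. Then $G:=\sum_jg_j$ satisfies $G\le A^{-1}$ and $\|G\|_1\le B$. The set $E:=\{G=A^{-1}\}$ has measure at most $AB$, and outside $E$ we have $g_j<c_j$ for every $j$. By Lemma \ref{fill} and Proposition \ref{L2},
$$\sum_j\int_{\R^2\setminus E}|T_j^\delta f_j-T_jg_j|\lesssim B,\qquad\Big\|\sum_jT_jg_j\Big\|_2^2\lesssim A^2\|G\|_\infty\|G\|_1\le AB.$$
Chebyshev's inequality gives $|\{|\sum_jT_j^\delta f_j|>1\}|\lesssim AB$. Theorem \ref{rot} follows by letting $\delta\to0$ and using homogeneity.\qed

\begin{proof}[Proof of Corollary \ref{dir}]
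It suffices to bound $f\mapsto\sum_j\one_{E_j}H_{v_j}f$ on $L^p$, uniformly over measurable partitions $(E_j)$ of $\R^2$. The adjoint is $h\mapsto-\sum_jH_{v_j}(\one_{E_j}h)$. It is of weak type $(1,1)$ by Theorem \ref{rot} and of restricted type $(2,2)$ by Proposition \ref{L2}, in both cases with constant $O((\log M)^\alpha)$. Marcinkiewicz interpolation gives the required bound on $L^{p'}$.
\end{proof}

\section{Proof of Theorem \ref{neg}}\label{secneg}

\subsection{A martingale model}
A \emph{system} consists of finitely many independent variables $X_i,Y_j$, uniformly distributed on $\R/\mathbb Z$, real numbers $a_i,b_j$ called their positions, and a finite nonempty set $\Gamma\subset\R$. For $\gamma\in\Gamma$, we reveal $X_i$ at time $a_i$ and $Y_j$ at time $b_j-\gamma$, and we require these times to be distinct. Let $\E_t^\gamma$ be the conditional expectation given the variables revealed at times $\le t$. Let $\mathcal H$ be the periodic Hilbert transform, and let $\mathcal H_j$ denote its action in $Y_j$. Define
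$$\mathfrak MF:=\sup_t\Big|\avg_{\gamma\in\Gamma}\E_t^\gamma F\Big|,\qquad d_jF:=\avg_{\gamma\in\Gamma}\mathcal H_j\E^\gamma_{b_j-\gamma}F,$$
$$\mathfrak TF:=\sum_jd_jF,\qquad\mathfrak SF:=\Big(\sum_j|d_jF|^2\Big)^{1/2}.$$
These operators are unchanged if all $a_i,b_j,\gamma$ are multiplied by a positive constant. They are also unchanged if a constant is added to all $a_i,b_j$, or to all $b_j,\gamma$. The next lemma uses the lacunary substitution familiar from \cite{Bo}.

\begin{lemma}\label{transfer}
If $\MM_\Omega$ is of weak type $(1,1)$ for all $\Omega\in L^1(\Sp^1)$, then $\|\mathfrak MF\|_{1,\infty}\le C\|F\|_1$ for all systems and all bounded $F$, with a single constant $C$. If $T_\Omega$ is of weak type $(1,1)$ for all odd $\Omega\in H^1(\Sp^1)$, then the same holds for $\mathfrak T$.
\end{lemma}

\begin{proof}
For a fixed test function $f$, the functions $\MM_\Omega f$ and $T_\Omega f$ depend continuously on $\Omega$ in $L^2$ norm. So the set of $\Omega$ for which the weak type constant is at most $k$ is closed in the relevant Banach space. By Baire's theorem and the quasi-triangle inequality, each hypothesis implies a uniform bound on the unit ball of that space.

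Take a system with all $a_i,b_j,\gamma$ positive, and let $R$ be large. Let $B_t$ be the average over $\gamma\in\Gamma$ of the convolutions with the $L^1$-normalized indicators of
$$[R^{-t},2R^{-t}]\times[-R^{-t-\gamma},R^{-t-\gamma}].$$
Then $\sup_t|B_tf|\lesssim\MM_\Omega f$, where $\Omega:=\avg_\gamma R^\gamma\one_{\{|y|\le R^{-\gamma}x\}}$ has $L^1(\Sp^1)$ norm $O(1)$.

Let $T$ be the average over $\gamma\in\Gamma$ of the operators with symbols $-i\delta\eta(\xi^2+\delta^2\eta^2)^{-1/2}$, where $\delta=R^{-\gamma}$. The kernel of such an operator is $c\,\delta^{-2}y\,(x^2+\delta^{-2}y^2)^{-3/2}$. On $\Sp^1$ it is even in $x$, odd in $y$, and $O(\delta^{-1}(1+|y|/\delta)^{-2})$. Its restriction to $\{\pm x>0,\ 2^l\le1+|y|/\delta<2^{l+1}\}$ is therefore $O(2^{-l})$ times an $H^1$ atom. So $T=T_\Om$ for an odd function $\Om$ of $H^1$ norm $O(1)$.

It suffices to consider a trigonometric polynomial $F$ with mean zero. Let $F_R(x,y)$ be obtained by substituting $X_i=\lfloor R^{a_i}\rfloor x$ and $Y_j=\lfloor R^{b_j}\rfloor y$. For large $R$, the spectrum of $F_R$ avoids the origin, so our symbols are continuous on it. Testing on $F_R\,\varphi(\cdot/r)$, with $\varphi\in C_c^\infty(\R^2)$ and $r\to\infty$, transfers the weak type bounds to $F_R$ on $\R^2/\mathbb Z^2$. For $B_t$ we use here only finitely many $t$, one in each component of the complement of the set of all times $a_i$, $b_j-\gamma$.

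Consider a character occurring in $F$. Its frequency satisfies $|\xi|\sim R^{a_i}$ and $|\eta|\sim R^{b_j}$, where $X_i$ and $Y_j$ are the variables of each kind with the largest position among those on which it depends. If there is no such variable, the corresponding frequency is zero. As $R\to\infty$, the symbols of $B_t$ and $T$ at this frequency therefore tend to the eigenvalues of $\avg_\gamma\E_t^\gamma$ and $\mathfrak T$ on the character. Finally, by Weyl's criterion, the joint distribution of the substituted variables tends to the uniform one. Letting $R\to\infty$ proves the lemma.
\end{proof}

\subsection{The construction}
Theorem \ref{neg} follows at once from Lemma \ref{transfer} and the next proposition.

\begin{proposition}
For every large integer $D$, there are a system and a bounded function $F\ge0$ of mean one such that each of the inequalities $\mathfrak MF\gtrsim D$ and $|\mathfrak TF|\gtrsim\sqrt D$ holds with probability $\gtrsim1$.
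\end{proposition}

\begin{proof}
Let $\eps:=D^{-2}$, $\lambda:=1-\eps/2$, and $w:=\one_{[-\eps/2,\eps/2]}$ on $\R/\mathbb Z$. Choose $K$ with $(1-\eps)^{2K}\le\eps$. We construct systems and functions $F_0,\dots,F_D\ge0$ with two properties:
\begin{enumerate}
\item[(a)] the conditional expectation of $F_d$ is $1$, given either all the $X_i$ or all the $Y_j$;
\item[(b)] the variables are matched in pairs $(X_i,Y_j)$, and $F_d$ is a function of the corresponding values $w(X_i+Y_j)$.
\end{enumerate}
We start with no variables, $\Gamma=\{0\}$, and $F_0=1$.

Given $F_d$, rescale its system so that all $|a_i|,|b_j|,|\gamma|\le1/10$. The new system consists of $K$ independent blocks. Block $k$ contains two copies $(X',Y')$ and $(X'',Y'')$ of the old variables, and four new variables. Their positions are $100k$ plus the following numbers:
$$\begin{array}{cccc|cccc}
X^0&X_i'&X^1&X_i''&Y^0&Y_j''&Y^1&Y_j'\\\hline
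0&1+a_i&2&10+a_i&0&1+b_j&2&10+b_j
\end{array}$$
The set $\Gamma$ is replaced by $(\Gamma+9)\cup(\Gamma-9)$. Using the variables of block $k$, put
$$u_k:=w(X^0+Y^1),\quad v_k:=w(X^1+Y^0),\quad F_k':=F_d(X',Y'),\quad F_k'':=F_d(X'',Y'').$$
With $\pi_k:=\prod_{l<k}(1-u_l)(1-v_l)$, define
$$F_{d+1}:=\frac{2-\eps}{\eps}\sum_{k=1}^K\pi_k\,u_kv_k\,F_k'F_k''+\pi_{K+1}.$$
Property (b) is clear, and (a) follows from $\eps(2-\eps)+(1-\eps)^2=1$.

The blocks are always revealed one after another. On the event $\pi_k=1$, the conditional expectation of $F_{d+1}$ given the first $k$ blocks is
$$\frac{2-\eps}{\eps}u_kv_kF_k'F_k''+(1-u_k)(1-v_k).$$
We follow this conditional expectation through block $k$, using (a).

For the parameter $\gamma+9$, the order is $Y^0,Y'',Y^1,X^0,(X',Y'),X^1,X''$, where $(X',Y')$ is revealed in the old order for $\gamma$. The conditional expectation equals $1$ until $X^0$ is revealed. While $(X',Y')$ is being revealed, it equals
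$$2\lambda u_k\,\E_t^\gamma F_k'+(1-\eps)(1-u_k),$$
where $t$ is the time in the old system.

For $\gamma-9$, the order is $X^0,X',X^1,Y^0,(X'',Y''),Y^1,Y'$. The conditional expectation equals $1$ until $Y^0$ is revealed, when it becomes $1-\eps+v_k$. While $(X'',Y'')$ is being revealed, it equals
$$2\lambda v_k\,\E_t^\gamma F_k''+(1-\eps)(1-v_k).$$
Where $u_kv_k=0$, it never depends on $Y'$.

Now average over the two halves of the new parameter set. On the event $\pi_ku_k(1-v_k)=1$, we obtain
\begin{equation}\label{alt1}
\mathfrak MF_{d+1}\ge\lambda\mathfrak MF_k'+\tfrac12,\qquad\mathfrak SF_{d+1}\ge\lambda\mathfrak SF_k'.
\end{equation}
On the event $\pi_kv_k(1-u_k)=1$, we obtain
\begin{equation}\label{alt2}
\mathfrak MF_{d+1}\ge\lambda\mathfrak MF_k'',\qquad(\mathfrak SF_{d+1})^2\ge\lambda^2(\mathfrak SF_k'')^2+\tfrac14|\mathcal Hw(X^1+Y^0)|^2.
\end{equation}
These $2K$ events are disjoint, and they are independent of all copies of the old variables. The events of the two kinds are equally likely, and their union has probability
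$$\frac{2\eps(1-\eps)}{\eps(2-\eps)}\big(1-(1-\eps)^{2K}\big)\ge(1-\eps)^2.$$
Moreover,
$$\mathcal Hw(x)=\frac1\pi\log\Big|\frac{\sin\pi(x+\eps/2)}{\sin\pi(x-\eps/2)}\Big|$$
exceeds $1/5$ in absolute value when $\eps/4\le|x|<\eps/2$. So the last term in \eqref{alt2} is at least $1/100$ with conditional probability at least $1/2$.

Apply \eqref{alt1} or \eqref{alt2} to $F:=F_D$, then to the selected copy of $F_{D-1}$, and so on. With probability at least $(1-\eps)^{2D}$, this can be done $D$ times, and conditionally on that event the successive outcomes are independent. Since $\lambda^D\to1$ and $(1-\eps)^{2D}\to1$, the law of large numbers shows that $\mathfrak MF\gtrsim D$ and $\mathfrak SF\gtrsim\sqrt D$ with probability tending to one.

Finally, by (b), changing the signs of both variables in a matched pair $(X_i,Y_j)$ preserves $F$. This change reverses the sign of $d_jF$ and leaves every other $d_{j'}F$ unchanged. Thus \eqref{PZ} applies to $\mathfrak TF=\sum_jd_jF$, and $|\mathfrak TF|\gtrsim\sqrt D$ with probability $\gtrsim1$.
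\end{proof}

\begin{thebibliography}{99}

\bibitem{Bh} A. Bhojak, \emph{On sharpness of $L\log L$ criterion for weak type $(1,1)$ boundedness of rough operators}, C. R. Math. \textbf{362} (2024), 1205--1213.

\bibitem{Bo} J. Bourgain, \emph{Some remarks on Banach spaces in which martingale difference sequences are unconditional}, Ark. Mat. \textbf{21} (1983), 163--168.

\bibitem{CZ} A. P. Calder\'on and A. Zygmund, \emph{On singular integrals}, Amer. J. Math. \textbf{78} (1956), 289--309.

\bibitem{CO} R. V. Chacon and D. S. Ornstein, \emph{A general ergodic theorem}, Illinois J. Math. \textbf{4} (1960), 153--160.

\bibitem{CF} S.-Y. A. Chang and R. Fefferman, \emph{The Calder\'on--Zygmund decomposition on product domains}, Amer. J. Math. \textbf{104} (1982), 455--468.

\bibitem{CJ} Y. Chen and Z. Ji, \emph{Hausdorff--Choquet angular spaces and weak-type $(1,1)$ bounds for rough maximal operators}, arXiv:2609.03785.

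\bibitem{Ch} M. Christ, \emph{Weak type $(1,1)$ bounds for rough operators}, Ann. of Math. \textbf{128} (1988), 19--42.

\bibitem{CR} M. Christ and J. L. Rubio de Francia, \emph{Weak type $(1,1)$ bounds for rough operators II}, Invent. Math. \textbf{93} (1988), 225--237.

\bibitem{CW} R. R. Coifman and G. Weiss, \emph{Extensions of Hardy spaces and their use in analysis}, Bull. Amer. Math. Soc. \textbf{83} (1977), 569--645.

\bibitem{Con} W. C. Connett, \emph{Singular integrals near $L^1$}, Proc. Sympos. Pure Math. \textbf{35} (1979), 163--165.

\bibitem{Cor} A. C\'ordoba, \emph{The Kakeya maximal function and the spherical summation multipliers}, Amer. J. Math. \textbf{99} (1977), 1--22.

\bibitem{De} C. Demeter, \emph{Singular integrals along $N$ directions in $\R^2$}, Proc. Amer. Math. Soc. \textbf{138} (2010), 4433--4442.

\bibitem{DD} C. Demeter and F. Di Plinio, \emph{Logarithmic $L^p$ bounds for maximal directional singular integrals in the plane}, J. Geom. Anal. \textbf{24} (2014), 375--416.

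\bibitem{Duo} J. Duoandikoetxea, \emph{Weighted norm inequalities for homogeneous singular integrals}, Trans. Amer. Math. Soc. \textbf{336} (1993), 869--880.

\bibitem{FS} C. Fefferman and E. M. Stein, \emph{$H^p$ spaces of several variables}, Acta Math. \textbf{129} (1972), 137--193.

\bibitem{RF} R. Fefferman, \emph{A theory of entropy in Fourier analysis}, Adv. Math. \textbf{30} (1978), 171--201.

\bibitem{GS} L. Grafakos and A. Stefanov, \emph{Convolution Calder\'on--Zygmund singular integral operators with rough kernels}, in Analysis of Divergence, Birkh\"auser, Boston, 1999, 119--143.

\bibitem{Ho} S. Hofmann, \emph{Weak $(1,1)$ boundedness of singular integrals with nonsmooth kernel}, Proc. Amer. Math. Soc. \textbf{103} (1988), 260--264.

\bibitem{Hu} S. M. Hudson, \emph{A covering lemma for maximal operators with unbounded kernels}, Michigan Math. J. \textbf{34} (1987), 147--151.

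\bibitem{Ka} G. A. Karagulyan, \emph{On unboundedness of maximal operators for directional Hilbert transforms}, Proc. Amer. Math. Soc. \textbf{135} (2007), 3133--3141.

\bibitem{LMP} I. {\L}aba, A. Marinelli, and M. Pramanik, \emph{On the maximal directional Hilbert transform}, Anal. Math. \textbf{45} (2019), 535--568.

\bibitem{Lai} X. Lai, \emph{Weak $(1,1)$ estimate for maximal truncated rough singular integral operator}, arXiv:2508.17737.

\bibitem{OSS} Y. Ouyang, D. Spector, and C. B. Stockdale, \emph{A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\R^n$}, arXiv:2608.18068.

\bibitem{Park} B. J. Park, \emph{Weighted estimates for multilinear singular integrals with rough kernels}, arXiv:2504.12119.

\bibitem{Se} A. Seeger, \emph{Singular integral operators with rough convolution kernels}, J. Amer. Math. Soc. \textbf{9} (1996), 95--105.

\bibitem{STW} A. Seeger, T. Tao, and J. Wright, \emph{Singular maximal functions and Radon transforms near $L^1$}, Amer. J. Math. \textbf{126} (2004), 607--647.

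\bibitem{Stef} A. Stefanov, \emph{Weak type estimates for certain Calder\'on--Zygmund singular integral operators}, Studia Math. \textbf{147} (2001), 1--13.

\bibitem{St} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, Princeton, 1970.

\bibitem{SW} E. M. Stein and N. J. Weiss, \emph{On the convergence of Poisson integrals}, Trans. Amer. Math. Soc. \textbf{140} (1969), 35--54.

\bibitem{Wa} D. K. Watson, \emph{Weighted estimates for singular integrals via Fourier transform estimates}, Duke Math. J. \textbf{60} (1990), 389--399.

\end{thebibliography}

\end{document}
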